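\documentclass[11pt,twoside]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\CP}{{\bf CP}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\lieg}{{\mathfrak g}}
\newcommand{\liep}{{\mathfrak p}}
\newcommand{\lieq}{{\mathfrak q}}
\newcommand{\lies}{{\mathfrak s}}
\newcommand{\lien}{{\mathfrak n}}
\newcommand{\hm}{\hat M}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newenvironment{pf}{\medskip\noindent{\bf Proof: }}{\hfill$\diamondsuit$\medskip}

\begin{document}

\title[Continuation of CR equivalences]{Analytic continuation of CR equivalences in indefinite signature}
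\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the continuation theorems of Pinchuk and Vitushkin to real-analytic hypersurfaces with nondegenerate indefinite Levi form. Continuation can fail only if the source and the target contain submanifolds, ruled by holomorphic curves, whose dimensions add up to at least that of the hypersurfaces. It follows that every local equivalence between two compact hypersurfaces of this kind in projective space is a projective transformation, as soon as one of them is of finite type.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ and $M'$ be real-analytic, Levi-nondegenerate hypersurfaces in complex manifolds $X$ and $X'$ of dimension $n+1$. A {\it local equivalence} $f:(M,x)\to(M',x')$ is a germ of biholomorphism from $(X,x)$ to $(X',x')$ which carries $M$ into $M'$. We are concerned with the question, going back to Poincar\'e, of how far such a germ can be continued.

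For spheres and hyperquadrics, local equivalences are projective transformations, by results of Poincar\'e, Tanaka and Alexander (see \cite{tanaka1}, \cite{alexander}). The strictly pseudoconvex case is also well understood. S.~Pinchuk \cite{pinchuk} proved that if $M'\subset\C^{n+1}$ is compact, strictly pseudoconvex and not spherical, then $f$ continues along every path of $M$. A.~Vitushkin, V.~Ezhov and N.~Kruzhilin \cite{vek}, \cite{vitushkin} obtained this in arbitrary complex manifolds, as a consequence of the {\it germ theorem}: $f$ extends to a neighborhood of $x$ whose size depends only on the two hypersurfaces.

When the Levi form is indefinite, non-sphericity is no longer a sufficient condition (see \cite{beloshapka} and Section \ref{sec.hopf}). The continuation theorems that we know beyond strict pseudoconvexity, such as those of R.~Shafikov \cite{shafikov} and of C.~D.~Hill and Shafikov \cite{hs}, require an {\it algebraic} target, because they use globally defined Segre varieties.

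We treat here analytic targets of any indefinite signature. The obstruction turns out to be carried by holomorphic curves. Say that a nonempty real-analytic submanifold $\Sigma\subset M$ is {\it ruled} if every point of $\Sigma$ lies on a smooth holomorphic curve contained in $\Sigma$. Submanifolds and curves need not be closed. We set
$$\delta(M)=\max\{\dim_\R\Sigma\ |\ \Sigma\subset M \text{ is ruled}\},$$
with $\delta(M)=-\infty$ when $M$ contains no holomorphic curve, that is, when $M$ is of finite type in the sense of D'Angelo. Balls in $X$ refer to an auxiliary Riemannian metric.

\begin{theorem}\label{thm.continuation}
Let $M$ and $M'$ be connected real-analytic hypersurfaces of dimension $2n+1$, with nondegenerate indefinite Levi forms. Assume that
\begin{equation}\tag{$*$}
\delta(M)+\delta(M')<2n+1.
\end{equation}
\begin{enumerate}
\item For all compact sets $C\subset M$ and $C'\subset M'$, there is $r>0$ such that every local equivalence $(M,x)\to(M',x')$ with $x\in C$ and $x'\in C'$ extends biholomorphically to the ball $B(x,r)$, and carries $M\cap B(x,r)$ into $M'$.
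\item If $M'$ is compact, every local equivalence continues, as a local equivalence, along every path of $M$.
\item If $M$ and $M'$ are both compact, every local equivalence extends to a CR diffeomorphism between their universal covers.
\end{enumerate}
\end{theorem}

Condition $(*)$ holds as soon as {\it one} of the two hypersurfaces is of finite type, and this is the generic situation (Section \ref{sec.generic}). It also holds when the holomorphic curves of each hypersurface fill a set of dimension at most $n$.

In projective space the conclusion is much stronger. We obtain the rigidity of hyperquadrics, with no assumption of algebraicity or simple connectedness. For algebraic targets, compare with the results on pseudoconcave submanifolds in \cite{hs}.

\begin{theorem}\label{thm.projective}
Let $M,M'\subset\CP^{n+1}$ be compact connected real-analytic hypersurfaces with nondegenerate indefinite Levi forms, satisfying $(*)$. Then every local equivalence from $M$ to $M'$ is the germ of a projective transformation, which maps $M$ onto $M'$.
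\end{theorem}

Both statements rest on a local result, which describes the way local equivalences can degenerate.

\begin{theorem}\label{thm.alternative}
Let $M$ and $M'$ be real-analytic hypersurfaces of dimension $2n+1$, with nondegenerate indefinite Levi forms. Let $f_k:(M,x_k)\to(M',x'_k)$ be local equivalences, with $x_k\to x\in M$ and $x'_k\to x'\in M'$. Then at least one of the following holds.
\begin{enumerate}
\item Along a subsequence, the $f_k$ extend biholomorphically to a common neighborhood $W$ of $x$ in $X$, carry $M\cap W$ into $M'$, and converge uniformly to a local equivalence $(M,x)\to(M',x')$.
\item Any neighborhoods $U\subset M$ of $x$ and $U'\subset M'$ of $x'$ contain ruled submanifolds $\Sigma$ and $\Sigma'$ such that $\dim\Sigma+\dim\Sigma'\geq 2n+1$.
\end{enumerate}
\end{theorem}

The theorem of S.~Webster and R.~Schoen \cite{webster}, \cite{schoen} on non-proper CR automorphism groups fails in indefinite signature \cite{ccm}. Taking $M=M'$ above, we see that it can only fail in the presence of many holomorphic curves.

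\begin{corollary}\label{cor.proper}
If $M$ is as in Theorem \ref{thm.continuation} and $\delta(M)\leq n$, then the CR automorphism group of $M$ acts properly, and for every $x\in M$ the group of local equivalences $(M,x)\to(M,x)$ is compact.
\end{corollary}

The appendix shows that Theorem \ref{thm.continuation} becomes false without $(*)$. It also shows that a source of finite type with Levi-degenerate points can obstruct continuation. We do not know whether $(*)$ is needed in Theorem \ref{thm.projective}.

Several of our tools come from the dynamics of geometric structures. Holonomy sequences, their effect on the curvature, and the integration of the subalgebra that they do not expand are used by C.~Frances \cite{frances} for conformal immersions, after A.~Zeghib's work on approximate stability \cite{zeghib}. The transport of holonomy along developed paths appears in \cite{fm}. In those papers the maps share a domain of definition. Here they are only germs, and the common domain is what has to be proved. We therefore work with the infinite jet of the curvature, and the main step (Proposition \ref{prop.gap}) is to move the base points to a position where the constraints on $M$ and on $M'$ are complementary.

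\section{Algebraic preliminaries}

\subsection{The hyperquadric}
Let $p+q=n$ with $p\geq q\geq1$. We endow $V=\C^{n+2}$ with a Hermitian form $\la\ ,\ \ra$ of signature $(p+1,q+1)$, linear in the first variable. The hyperquadric $Q\subset{\bf P}(V)$ is the set of isotropic lines, and $G$ is the group of projective transformations preserving $Q$. Thus $G=\mathrm{PU}(p+1,q+1)$ if $p\neq q$. If $p=q$, there is a second component, which spares us from choosing a sign for the Levi form. We identify the Lie algebra $\lieg$ with $\mathfrak{su}(V)\simeq\mathfrak u(V)/i\R$.

Fix an isotropic vector $e_0\neq0$, and let $P\subset G$ be the stabilizer of $o=[e_0]$. The map $\xi\mapsto\xi e_0$ identifies $\lieg/\liep=T_oQ$ with a real hyperplane of $V/\C e_0$. The complex tangent space of $Q$ at $o$ is then $e_0^\perp/\C e_0$.

For $u,v\in V$, we define $u\wedge v\in\mathfrak u(V)$ by
$$(u\wedge v)\,w=\la w,v\ra u-\la w,u\ra v,$$
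and we use the same notation for its class in $\lieg$.

\subsection{Gradings}\label{sec.gradings}
We call {\it grading} an element $S\in\mathfrak{su}(V)$ which is diagonalizable with real eigenvalues, the largest being $1$. Write $V=\bigoplus V_\lambda$ for its eigenspaces, and use the obvious notation $V_{\leq\lambda}$, $V_{>\lambda}$, and so on. We have $\la V_\lambda,V_\mu\ra=0$ unless $\lambda+\mu=0$, and the form pairs $V_\lambda$ with $V_{-\lambda}$ nondegenerately. In particular the smallest eigenvalue is $-1$, and
\begin{equation}\label{eq.count}
\dim V_{\leq\lambda}+\dim V_{\leq-\lambda}=n+2+\dim V_\lambda .
\end{equation}
The {\it height} of $S$ is the largest $\lambda$ such that $e_0$ has a nonzero component in $V_\lambda$.

The eigenvalues of $S$ in a representation of $G$ are called {\it weights}. The weights of $\lieg=\bigoplus\lieg_\alpha$ lie in $[-2,2]$, and $u\wedge v\in\lieg_{\lambda+\mu}$ when $u\in V_\lambda$ and $v\in V_\mu$. A tensor $T\in(\lieg^*)^{\otimes m}\otimes\lieg$ has no component of positive weight if and only if
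\begin{equation}\label{eq.weights}
T(\lieg_{\leq\alpha_1},\ldots,\lieg_{\leq\alpha_m})\subset\lieg_{\leq\alpha_1+\cdots+\alpha_m}\quad\text{for all }\alpha_1,\ldots,\alpha_m\in\R.
\end{equation}

\section{Geometry on the Cartan bundle of a hypersurface}

\subsection{The equivalence problem}
We use the theorem of E.~Cartan, N.~Tanaka, S.~S.~Chern and J.~Moser in the following form (\cite{cm}, \cite{tanaka2}; see \cite[Section 4.2.4]{cs}). To a real-analytic hypersurface $M$ of Levi signature $(p,q)$ are attached a principal $P$-bundle $\pi:\hm\to M$ and a Cartan connection $\omega:T\hm\to\lieg$, both real-analytic, with these properties.
\begin{itemize}
\item For $b\in\hm$, the isomorphism $\iota_b:\lieg/\liep\to T_{\pi(b)}M$ induced by $\omega_b^{-1}$ maps $e_0^\perp/\C e_0$ complex-linearly onto the complex tangent space of $M$.
\item Local equivalences correspond bijectively to germs of bundle isomorphisms preserving the connections.
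\item The curvature $d\omega(\cdot,\cdot)+[\omega(\cdot),\omega(\cdot)]$ is horizontal and takes its values in $\liep$.
\end{itemize}

For $\xi\in\lieg$, let $\hat\xi$ be the vector field with $\omega(\hat\xi)=\xi$. Evaluating the curvature on these fields gives a function $\kappa:\hm\to\Lambda^2\lieg^*\otimes\lieg$. Its derivatives
$$D^j\kappa(\xi_1,\ldots,\xi_j,\xi,\eta)=\hat\xi_1\cdots\hat\xi_j\,\big(\kappa(\xi,\eta)\big),\qquad j\geq0,$$
also take their values in $\liep$. The whole group $G$ acts on $(\lieg^*)^{\otimes (j+2)}\otimes\lieg$, and
\begin{equation}\label{eq.equivariance}
D^j\kappa(b\,h)=h^{-1}\cdot D^j\kappa(b)\qquad(b\in\hm,\ h\in P).
\end{equation}
Objects attached to $M'$ carry a prime. For $b\in\hm$ and $b'\in\hm'$, we write
$$b\sim b'\quad\text{if}\quad D^j\kappa(b)=D^j\kappa'(b')\ \text{ for all }j\geq0.$$
This is a closed relation.

\subsection{Integral manifolds}
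Recall Nagano's theorem \cite{nagano}: if $\mathcal L$ is a Lie algebra of real-analytic vector fields, then through each point passes an analytic submanifold whose tangent space, at each of its points, is the evaluation of $\mathcal L$. It has two classical consequences.

\begin{lemma}\label{lem.frobenius}
Let $b\in\hm$ and $b'\in\hm'$.
\begin{enumerate}
\item One has $b\sim b'$ if and only if the lift of some local equivalence maps $b$ to $b'$.
\item Let $\lies\subset\lieg$ be a subalgebra such that $D^j\kappa(b)(\lies,\ldots,\lies)\subset\lies$ for all $j\geq0$. Then the distribution $\omega^{-1}(\lies)$ has an analytic integral manifold through $b$.
\end{enumerate}
\end{lemma}

\begin{pf}
for vector fields $Z_1,Z_2$ on $\hm$, the definition of the curvature reads
$$\omega([Z_1,Z_2])=Z_1\,\omega(Z_2)-Z_2\,\omega(Z_1)+[\omega(Z_1),\omega(Z_2)]-\kappa(\omega(Z_1),\omega(Z_2)).$$
By induction, the value of $\omega$ on an iterated bracket of fields $\hat\xi_i$ is a universal sum of terms, obtained from the $\xi_i$ by repeated application of the bracket of $\lieg$ and of the tensors $D^j\kappa$.

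Under the hypothesis of (2), the Lie algebra generated by the $\hat\xi$, $\xi\in\lies$, therefore evaluates to $\omega_b^{-1}(\lies)$ at $b$. Nagano's submanifold through $b$ has dimension $\dim\lies$. The fields $\hat\xi$, $\xi\in\lies$, are tangent to it, so they span its tangent spaces.

If $b\sim b'$, the same argument applies to the fields $(\hat\xi,\hat\xi')$, $\xi\in\lieg$, on $\hm\times\hm'$. It gives an integral manifold of dimension $\dim\lieg$ through $(b,b')$, which is locally the graph of a diffeomorphism preserving the connections. This diffeomorphism commutes with the infinitesimal action of $P$, hence extends to a germ of bundle isomorphism. The converse in (1) is clear.
\end{pf}

\begin{lemma}\label{lem.paths}
Let $\beta:[0,1]\to\hm$ and $\beta':[0,1]\to\hm'$ be piecewise $C^1$ paths with $\omega(\dot\beta)=\omega'(\dot\beta')$. If $\beta(0)\sim\beta'(0)$, then $\beta(1)\sim\beta'(1)$.
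\end{lemma}

\begin{pf}
the set of $t$ such that $\beta(t)\sim\beta'(t)$ is closed. Near such a $t$, the isomorphism given by Lemma \ref{lem.frobenius} maps $\beta$ to a solution of the Cauchy problem satisfied by $\beta'$. Hence the set is also open.
\end{pf}

\subsection{Aligned frames and holomorphic curves}

\begin{definition}
Let $S$ be a grading. A frame $b\in\hm$ is {\rm $S$-aligned} if none of the tensors $D^j\kappa(b)$, $j\geq 0$, has a component of positive weight.
\end{definition}

\begin{proposition}\label{prop.aligned}
Let $S$ be a grading of height $\lambda$, and put $m=\dim V_{\leq\lambda}$. If $b$ is $S$-aligned, then $\pi(b)$ lies on an analytic submanifold $\Sigma\subset M$ with
$$\dim\Sigma\geq 2m-2\ \text{ if }\lambda<0,\qquad \dim\Sigma\geq2m-3\ \text{ if }\lambda\geq0.$$
Moreover $\Sigma$ is ruled, unless $V_{-1}=\C e_0$.
\end{proposition}

\begin{pf}
let $\lieq=\lieg_{\leq0}$. By (\ref{eq.weights}) and Lemma \ref{lem.frobenius}, the distribution $\omega^{-1}(\lieq)$ has a connected integral manifold $\hat\Sigma$ through $b$. The restriction of $\pi$ to $\hat\Sigma$ has constant rank $\dim\lieq/(\lieq\cap\liep)$. After shrinking $\hat\Sigma$, its image $\Sigma$ is a submanifold of that dimension.

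Choose $u\in V_{-\lambda}$ with $\la e_0,u\ra=1$. For $v\in V_{\leq\lambda}\cap e_0^\perp$, the element $v\wedge u$ belongs to $\lieq$ and maps $e_0$ to $v$. If $\lambda<0$, then $V_{\leq\lambda}\subset e_0^\perp$, and we get $2m-2$ real directions modulo $\C e_0$. If $\lambda\geq0$, we get $2m-4$ directions in this way. In that case $(iu)\wedge u$ also belongs to $\lieq$, and it maps $e_0$ to $2iu\notin e_0^\perp$. This proves the bounds on $\dim\Sigma$.

\begin{fact}
Every frame of $\hat\Sigma$ is $S$-aligned.
\end{fact}

Indeed, take $\xi_i\in\lieg_{\leq\alpha_i}$, and consider $D^j\kappa(\xi_1,\ldots,\xi_{j+2})$ modulo $\lieg_{\leq\sum\alpha_i}$, as an analytic function on $\hat\Sigma$. By (\ref{eq.weights}), it vanishes at $b$ together with all its derivatives along the fields $\hat\xi$, $\xi\in\lieq$. It is thus identically zero.

Assume now that $V_{-1}\neq\C e_0$. It is enough to find a subalgebra $\lies\subset\lieq$ such that:
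\begin{itemize}
\item[(a)] $D^j\kappa(\lies,\ldots,\lies)\subset\lies$ for all $j$, at every $S$-aligned frame;
\item[(b)] the image of $\lies$ in $\lieg/\liep$ is a nonzero complex subspace of $e_0^\perp/\C e_0$.
\end{itemize}
For then an integral manifold of $\omega^{-1}(\lies)$ passes through each point of $\hat\Sigma$, and its germ lies in $\hat\Sigma$. Its projection is locally a submanifold of $\Sigma$ whose tangent spaces are nonzero complex subspaces of $TX$, hence a complex submanifold of positive dimension.

{\it First case: $\lambda<1$.} Here $e_0$ is orthogonal to $V_{-1}$. The subspace $\Pi=V_{-1}+\C e_0$ is totally isotropic, of dimension at least $2$. Let $\lies$ be the stabilizer of $\Pi$ in $\lieq$. Since $\lieq$ preserves $V_{-1}$ and $\liep$ preserves $\C e_0$, we have $\lieq\cap\liep\subset\lies$. At an aligned frame, $D^j\kappa(\lieq,\ldots,\lieq)\subset\lieq\cap\liep$, whence (a). For $v\in V_{-1}$, the element $v\wedge u$ has weight $-1-\lambda\leq0$, maps $\Pi$ into $\C v$, and maps $e_0$ to $v$. So the image of $\lies$ in $\lieg/\liep$ is $\Pi/\C e_0$, whence (b).

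{\it Second case: $\lambda=1$.} Here $u\in V_{-1}$. The sum of $V_{<0}$ and of a maximal totally isotropic subspace of $V_0$ is totally isotropic, of dimension $q+1\geq2$. It therefore contains a nonzero vector $v$ orthogonal to $e_0$. Since $e_0\notin V_{\leq0}$, this vector is not a multiple of $e_0$. Put
$$\lies=\{(\zeta v)\wedge u\ |\ \zeta\in\C\}+(\lieg_{-2}\cap\liep)\ \subset\ \lieg_{\leq-1}.$$
The span of $u$ and $v$ is totally isotropic, and $\lieg_{<-2}=0$, so $\lies$ is abelian. At an aligned frame, (\ref{eq.weights}) gives $D^j\kappa(\lies,\ldots,\lies)\subset\lieg_{-2}\cap\liep$, whence (a). Finally, $(\zeta v)\wedge u$ maps $e_0$ to $\zeta v$, whence (b).
\end{pf}

\section{Degenerating sequences of germs: proof of Theorem \ref{thm.alternative}}

Let $(f_k)$ be as in the theorem. Choose frames $b_k\in\hm$ over $x_k$ and $b'_k\in\hm'$ over $x'_k$, converging to frames $b$ and $b'$. The {\it holonomy sequence} of $(f_k)$ is the sequence $(h_k)$ of $P$ defined by $f_k(b_k)=b'_kh_k$. Thus
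\begin{equation}\label{eq.holonomy}
b_k\sim b'_kh_k .
\end{equation}

\subsection{First case: the holonomy has a bounded subsequence}
We may assume that $b'_kh_k$ converges to a frame $b''$, and then $b\sim b''$. Let $\exp_\beta(\xi)$ be the image of a frame $\beta$ by the time one of the flow of $\hat\xi$, and let $\lien$ be a complement of $\liep$ in $\lieg$. For $(\beta,\beta')$ close to $(b,b'')$, the map
$$\Phi_{\beta,\beta'}=\pi'\circ\exp_{\beta'}\circ\,(\pi\circ\exp_\beta|_{\lien})^{-1}$$
is defined on a fixed neighborhood of $x$ in $M$, and is jointly real-analytic in $\beta$, $\beta'$ and the point. When $\beta\sim\beta'$, it coincides near $\pi(\beta)$ with the corresponding local equivalence.

Take holomorphic coordinates $(z,w)\in\C^n\times\C$ centered at $x$, in which $M$ has an equation $\bar w=\Theta(z,\bar z,w)$, and a chart of $X'$ at $x'$. Then $\Phi_{\beta,\beta'}=\phi_{\beta,\beta'}(z,\bar z,w)$, where $\phi_{\beta,\beta'}(z,\zeta,w)$ is holomorphic on a fixed polydisc and depends continuously on $(\beta,\beta')$. If $\beta\sim\beta'$, the tangential Cauchy-Riemann equations say that $\phi_{\beta,\beta'}$ does not depend on $\zeta$, so it is the holomorphic extension of the equivalence. Since $\phi_{b,b''}$ is a biholomorphism near $x$, so are the nearby maps, on a fixed smaller polydisc. This is conclusion (1).

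\subsection{Second case: the holonomy tends to infinity}
From now on $(h_k)$ leaves every compact subset of $P$. We fix neighborhoods $U$ and $U'$, and prove conclusion (2).

We use the Cartan decomposition of $G$. There is a positive definite Hermitian norm $|\cdot|$ on $V$ for which
$$h_k=l'_k\,a_k\,l_k,\qquad a_k=e^{A_k},$$
where $l_k,l'_k\in G$ are unitary, and the $A_k\in\mathfrak{su}(V)$ are real and diagonal in a fixed orthonormal basis. The largest eigenvalue $\tau_k$ of $A_k$ tends to infinity. After extraction, $l_k\to l$, $l'_k\to l'$, and $A_k/\tau_k$ converges to a grading $A$. Until Section \ref{sec.end}, weights and eigenspaces refer to $A$. In any representation of $\mathrm{SU}(V)$, the element $a_k$ preserves each weight space, and
\begin{equation}\label{eq.rates}
|a_kT|=e^{(\alpha+o(1))\tau_k}\,|T|\quad\text{uniformly for }T\text{ of weight }\alpha .
\end{equation}

We shall see that (\ref{eq.holonomy}) makes $b$ and $b'$ aligned frames. This is not sufficient, because both gradings may fall under the exception in Proposition \ref{prop.aligned}. We must first move the base points.

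\subsubsection{Moving the base points}
We give $Q$ the metric induced by the Fubini-Study metric of $|\cdot|$. A scalar product on $\lieg$ defines Riemannian metrics on $\hm$ and $\hm'$, and a left-invariant one on $G$. Choose $\rho>0$ such that the closed balls of radius $2\rho$ about $b$ and $b'$ are compact and project into $U$ and $U'$. Let $s$ be a smooth section of $G\to Q=G/P$ near $o$, with $s(o)=1$. Choose $\epsilon>0$ such that, for every path $c$ issuing from $o$ and of length less than $\epsilon$, the path $s\circ c$ is defined and has length less than $\rho$.

\begin{definition}
A pair $(y,z)\in Q\times Q$ is {\rm accessible} if, along some subsequence, there are piecewise $C^1$ paths $c_k:[0,1]\to Q$ with $c_k(0)=o$, such that $c_k(1)\to y$, $h_kc_k(1)\to z$, and
$$\limsup\big(\operatorname{length}(c_k)+\operatorname{length}(h_kc_k)\big)<\epsilon .$$
\end{definition}

The pair $(o,o)$ is accessible. For an accessible pair, let $\nu$ be the {\it largest} weight in which the line $ly$ has a nonzero component, and let $\mu$ be the {\it smallest} weight in which the line $l'^{-1}z$ has a nonzero component. The first line is a limit of lines $[Y_k]$, and the second is the limit of $[a_kY_k]$. It follows from (\ref{eq.rates}) that $\nu\leq\mu$.

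\begin{lemma}\label{lem.move}
Let $(y,z)$ be accessible. Along a subsequence, there are frames $\beta_k\to\beta$ over $U$ and $\beta'_k\to\beta'$ over $U'$ such that:
\begin{enumerate}
\item there is a local equivalence from $(M,\pi(\beta_k))$ to $(M',\pi'(\beta'_k))$;
\item $\beta$ is aligned for a conjugate of $A$ of height $\nu$;
\item $\beta'$ is aligned for a conjugate of $-A$ of height $-\mu$.
\end{enumerate}
\end{lemma}

\begin{pf}
put $c'_k=h_kc_k$, and let $\omega_G$ be the Maurer-Cartan form. For large $k$, the choice of $\epsilon$ allows us to solve on $[0,1]$ the equations
$$\omega(\dot\gamma_k)=\omega_G\Big(\frac d{dt}s(c_k)\Big),\qquad\omega'(\dot\gamma'_k)=\omega_G\Big(\frac d{dt}s(c'_k)\Big),$$
with $\gamma_k(0)=b_k$ and $\gamma'_k(0)=b'_k$. The solutions stay in the two compact balls. The path
$$p_k(t)=s(c'_k(t))^{-1}\,h_k\,s(c_k(t))$$
lies in $P$ and starts at $h_k$. The axioms of a Cartan connection give
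$$\omega'\Big(\frac d{dt}(\gamma'_kp_k)\Big)=\Ad(p_k^{-1})\,\omega'(\dot\gamma'_k)+\omega_G(\dot p_k)=\omega_G\Big(\frac d{dt}\big(s(c'_k)p_k\big)\Big).$$
As $s(c'_k)p_k=h_ks(c_k)$, the last term equals $\omega(\dot\gamma_k)$. Set $\beta_k=\gamma_k(1)$ and $\beta'_k=\gamma'_k(1)$. By (\ref{eq.holonomy}) and Lemma \ref{lem.paths}, we have $\beta_k\sim\beta'_kp_k(1)$, which proves (1). We extract so that $\beta_k\to\beta$ and $\beta'_k\to\beta'$.

The elements $g_k=l_ks(c_k(1))$ and $g'_k=l'^{-1}_ks(c'_k(1))$ converge to elements $g$ and $g'$, with $go=ly$ and $g'o=l'^{-1}z$. Relation (\ref{eq.equivariance}) yields
$$g'_k\cdot D^j\kappa'(\beta'_k)=a_k\cdot\big(g_k\cdot D^j\kappa(\beta_k)\big).$$
Both the left-hand side and the term in parentheses converge. By (\ref{eq.rates}), the tensor $g\cdot D^j\kappa(\beta)$ has no component of positive weight, and $g'\cdot D^j\kappa'(\beta')$ has none of negative weight. Hence $\beta$ is aligned for $\Ad(g^{-1})A$, whose height is $\nu$, and $\beta'$ is aligned for $-\Ad(g'^{-1})A$, whose height is $-\mu$.
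\end{pf}

\subsubsection{Choice of an accessible pair}

\begin{proposition}\label{prop.gap}
There is an accessible pair for which $\nu=\mu$.
\end{proposition}

We will control lengths by the following observation.

\begin{fact}\label{fact.length}
Let $R:\R\to V$ be a polynomial of degree at most $2$, without zeros on an interval $I$. If the path $[R(t)]$, $t\in I$, stays in a ball of ${\bf P}(V)$ of small radius $\eta$, then its length is at most $C_0\eta$, where $C_0$ depends only on $n$.
\end{fact}

Indeed, in a unitary affine chart centered at the center of the ball, each real coordinate of the path is a rational function of degree at most $4$. It is either constant, or takes each value at most four times.

\medskip\noindent{\bf Proof of Proposition \ref{prop.gap}: }
the difference $\mu-\nu$ takes finitely many values. Choose an accessible pair $(y,z)$ which minimizes it, and suppose that $\nu<\mu$. Exchanging $M$ and $M'$ replaces $h_k$ by $h_k^{-1}$, $A$ by $-A$, and $(\nu,\mu)$ by $(-\mu,-\nu)$. We may therefore assume that $\nu+\mu\geq0$.

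Let $Y_k$ be a unit vector on the line $l_kc_k(1)$. We may assume that $Y_k$ converges to a vector $Y\in V_{\leq\nu}$. The lines $[a_kY_k]$ converge to $l'^{-1}z$, which lies in $V_{\geq\mu}$. Given a small $\eta>0$, we construct paths $Y_k(t)$ of isotropic vectors, polynomial of degree at most $2$ and starting at $Y_k$, such that for large $k$:
\begin{itemize}
\item[(i)] $Y_k(t)$ stays within $C_1\eta$ of $Y$, with $C_1$ independent of $k$ and $\eta$;
\item[(ii)] the component in $V_{>\nu}$ of the endpoint has norm at least $\eta$;
\item[(iii)] $[a_kY_k(t)]$ tends to $l'^{-1}z$ as $k\to\infty$, uniformly in $t$.
\end{itemize}
Granting this, we append the path $l_k^{-1}[Y_k(t)]$ to $c_k$. By Fact \ref{fact.length}, the sum of the two lengths increases by at most $O(\eta)+o(1)$. For $\eta$ small enough, and after extraction, we obtain an accessible pair $(\tilde y,z)$. It has the same $\mu$ by (iii), and a larger $\nu$ by (ii). This contradicts minimality.

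{\it Construction when $\nu<0$.} Write $Y_k=u_k+v_k+w_k$, where $u_k\in V_{\leq\nu}$, $w_k\in V_{\geq-\nu}$, and the weights of $v_k$ lie strictly between $\nu$ and $-\nu$. Then $u_k\to Y$, while $v_k$ and $w_k$ tend to $0$. Since $\mu\geq-\nu$, we have $w_k\neq0$ for large $k$, and
$$|a_ku_k|+|a_kv_k|=o(|a_kw_k|).$$
Put $Y_k(t)=u_k+tv_k+t^2w_k$, where $t$ increases from $1$ until $|tv_k+t^2w_k|=\eta$. The orthogonality relations of Section \ref{sec.gradings} give
$$\la Y_k(t),Y_k(t)\ra=t^2\big(2\re\la u_k,w_k\ra+\la v_k,v_k\ra\big)=t^2\la Y_k,Y_k\ra=0.$$
Properties (i) and (ii) are clear. Property (iii) holds because $t^{-2}a_kY_k(t)=a_kw_k+o(|a_kw_k|)$, uniformly for $t\geq1$.

{\it Construction when $\nu\geq0$.} There is an isotropic vector $e\in V_{-\nu}$ with $\la Y,e\ra=1$. This is clear if $\nu>0$. If $\nu=0$, it holds because the component of $Y$ in the nondegenerate space $V_0$ is nonzero and isotropic.

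Write $Y_k=u_k+w_k$ with $u_k\in V_{\leq\nu}$ and $w_k\in V_{>\nu}$. Then $w_k\to0$. Since $\mu>\nu$, we have $w_k\neq0$ for large $k$, and $|a_ku_k|=o(|a_kw_k|)$. Put
$$\theta_k=\frac{\re\la Y_k,w_k\ra}{\re\la Y_k,e\ra}=O(|w_k|),\qquad Y_k(t)=Y_k+t(w_k-\theta_ke),\quad 0\leq t\leq\frac\eta{|w_k|}.$$
The span of $w_k$ and $e$ is totally isotropic, and $\re\la Y_k,w_k-\theta_ke\ra=0$. So $Y_k(t)$ is isotropic, and it satisfies (i) and (ii). The weights of $w_k$ are strictly larger than the weight $-\nu$ of $e$, so (\ref{eq.rates}) gives $|\theta_ka_ke|=o(|a_kw_k|)$. Hence $(1+t)^{-1}a_kY_k(t)=a_kw_k+o(|a_kw_k|)$ uniformly for $t\geq0$, which is (iii).\hfill$\diamondsuit$

\subsubsection{Conclusion}\label{sec.end}
We apply Lemma \ref{lem.move} to the pair given by Proposition \ref{prop.gap}. The frames $\beta$ and $\beta'$ are aligned for gradings $S$ and $S'$ of heights $\nu$ and $-\nu$, whose eigenvalues have the same multiplicities as those of $A$. Proposition \ref{prop.aligned} provides submanifolds $\Sigma\subset U$ and $\Sigma'\subset U'$. If $\nu\neq0$, relation (\ref{eq.count}) gives
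$$\dim\Sigma+\dim\Sigma'\geq2(n+2+\dim V_\nu)-5\geq2n+1 .$$
If $\nu=0$, the nondegenerate space $V_0$ contains a nonzero isotropic vector. Then $\dim V_0\geq2$, and
$$\dim\Sigma+\dim\Sigma'\geq2(n+2+\dim V_0)-6\geq2n+2 .$$
Conclusion (2) follows, unless the lowest eigenspace of $S$ or of $S'$ is $\C e_0$.

By symmetry, assume that this happens for $S$. Then $\nu=-1$, and $S'$ has height $1$. By Proposition \ref{prop.aligned}, $\Sigma'$ is ruled and has dimension $2n+1$, so it is a neighborhood of $\pi'(\beta')$ in $M'$. It contains $\pi'(\beta'_k)$ for large $k$. By Lemma \ref{lem.move}(1), a neighborhood of $\pi(\beta_k)$ in $U$ is ruled as well, and we take it for $\Sigma$. This completes the proof of Theorem \ref{thm.alternative}.

\begin{remark}
{\rm The hypothesis $q\geq1$ was used only in the second case of Proposition \ref{prop.aligned}. If $q=0$, one of the two heights is $1$. For that grading $\lieg=\lieg_{\leq-1}\oplus\liep$, so alignment forces $\kappa=0$ over an open set. One recovers in this way the germ theorem of \cite{vek}, \cite{vitushkin}.}
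\end{remark}

\section{Continuation along paths: proof of Theorem \ref{thm.continuation}}

Condition $(*)$ excludes conclusion (2) of Theorem \ref{thm.alternative}.

If assertion (1) failed, there would be local equivalences $f_k$, with source points in $C$ and target points in $C'$, none of which extends as stated to the ball of radius $1/k$. After extracting so that these points converge, we would contradict conclusion (1) of Theorem \ref{thm.alternative}.

For (2), let $\gamma:[0,1]\to M$ be a path. We apply (1) with $C=\gamma([0,1])$ and $C'=M'$, and cut $\gamma$ into finitely many arcs of diameter less than $r$. The germ then continues along each arc in turn.

For (3), the monodromy theorem and (2) extend $f$ to a CR map $F:\tilde M\to\tilde M'$ between the universal covers. Likewise, $f^{-1}$ extends to $F':\tilde M'\to\tilde M$. Both composites are analytic and equal the identity near the base points, so $F'=F^{-1}$.

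Corollary \ref{cor.proper} follows in the same way. If $\delta(M)\leq n$, the preceding section shows that all holonomy sequences of local equivalences of $M$, with convergent source and target points, are bounded. The group of local equivalences fixing $\pi(b)$ is identified with the closed subgroup $\{h\in P\ |\ b\sim bh\}$, which is thus compact. The automorphism group acts properly on $\hm$, since it is a closed group of isometries of the metric defined by $\omega$. Boundedness of the holonomy transfers this property to the action on $M$.

\section{Hypersurfaces of projective space: proof of Theorem \ref{thm.projective}}

We put $N=n+1$, and use the Fubini-Study metric, with K\"ahler form $\omega_{FS}$. Pseudoconvex domains over $\CP^N$ have been applied to continuation problems before, for instance in \cite{ns}. We need the following result of A.~Takeuchi \cite{takeuchi}.

\begin{theorem}[Takeuchi]\label{thm.takeuchi}
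Let $\Omega\to\CP^N$ be a connected, unramified, locally pseudoconvex Riemann domain, distinct from $\CP^N$. Let $d$ be the distance to its boundary. Then $i\partial\bar\partial(-\log d)\geq c\,\omega_{FS}$ in the sense of currents, for a constant $c>0$.
\end{theorem}

\subsection{The Schwarzian derivative}
Let $f$ be a local biholomorphism of $\CP^N$. In affine coordinates, its Schwarzian derivative $\mathcal S_f$ is the trace-free part of $(Df)^{-1}D^2f$. This is a well-defined holomorphic section of $\mathcal E=\mathrm{Sym}^2T^*\CP^N\otimes T\CP^N$, and it vanishes identically if and only if $f$ is projective (see \cite{ko}).

The bundle $\mathcal E$ has no nonzero global section. Indeed, along a line $\ell$, such a section induces a morphism from $\mathrm{Sym}^2T\ell=\mathcal O(4)$ to $T\CP^N|_\ell=\mathcal O(2)\oplus\mathcal O(1)^{N-1}$, which must vanish.

Now let $f$ be a local equivalence from $M$ to $M'$. Let $\Omega$ be the domain of existence of $\mathcal S_f$, namely the connected component of this germ in the \'etal\'e space of holomorphic sections of $\mathcal E$. Like every domain of existence, $\Omega$ is locally pseudoconvex. If $\Omega=\CP^N$, then $\mathcal S_f=0$ and $f$ is projective. The compact connected analytic hypersurfaces $f(M)$ and $M'$ then share an open subset, so they are equal. It remains to exclude the case $\Omega\neq\CP^N$.

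\subsection{A maximum principle}
Assume that $\Omega\neq\CP^N$, and put $\varphi=-\log d$. Let $\mathcal M\subset\Omega$ be the set of those points which are germs $\mathcal S_g$, for a local equivalence $g$ from $M$ to $M'$. This set is nonempty. Let $r$ be given by Theorem \ref{thm.continuation}(1), for $C=M$ and $C'=M'$. If $\sigma\in\mathcal M$ lies over $x\in M$, then the ball $B(x,r)$ lifts to a neighborhood of $\sigma$ in $\Omega$, and $M\cap B(x,r)$ lifts into $\mathcal M$. In particular $d\geq r$ on $\mathcal M$, and
$$\sup_{\mathcal M}\varphi\leq-\log r<\infty .$$

Let $\varrho$ be a defining function of $M$ in a chart at $x$. The Levi form being indefinite, there is a unit complex tangent vector $v$ on which it vanishes. Choose $w$ such that
$$\sum_i\frac{\partial\varrho}{\partial z_i}(x)\,w_i+\frac12\sum_{i,j}\frac{\partial^2\varrho}{\partial z_i\partial z_j}(x)\,v_iv_j=0 .$$
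The holomorphic disc $\psi(\zeta)=x+\zeta v+\zeta^2w$ satisfies $\varrho(\psi(\zeta))=O(|\zeta|^3)$. By compactness of $M$, these choices and estimates can be made uniformly in $x$.

We lift the disc through $\sigma$. By Theorem \ref{thm.takeuchi}, for small $t>0$ the mean of $\varphi\circ\psi$ on the circle $|\zeta|=t$ is at least $\varphi(\sigma)+c_1t^2$. Each point of this circle is within $O(t^3)$ of $\mathcal M$, and $\varphi$ is locally $(2/r)$-Lipschitz where $d>r/2$. Therefore
$$\sup_{\mathcal M}\varphi\geq\varphi(\sigma)+c_1t^2-c_2t^3,$$
where $c_1,c_2>0$ and the admissible range of $t$ do not depend on $\sigma$. Fixing a small $t<c_1/c_2$ and taking the supremum over $\sigma\in\mathcal M$, we reach a contradiction. Theorem \ref{thm.projective} is proved.

\section{Appendix: on the hypotheses of Theorem \ref{thm.continuation}}

\subsection{Condition $(*)$ is generic}\label{sec.generic}
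Suppose that $\{\varrho=0\}\subset X$ contains a holomorphic curve. At a smooth point $x$ of the curve, there is an immersed holomorphic germ $\psi$ for which the $j$-jet of $\varrho\circ\psi$ vanishes. The $j$-jets of germs $\psi$ based at $x$ depend on $2(n+1)j$ real parameters. For each of them, the vanishing imposes $(j+1)(j+2)/2$ independent linear conditions on the $j$-jet of $\varrho$. For large $j$, the jets of $\varrho$ in question thus lie in a closed, fiberwise semi-algebraic set of codimension greater than $\dim_\R X$.

By Thom's transversality theorem, the functions whose jets avoid this set over a given compact set form an open dense set. Since real-analytic functions are dense, every compact analytic hypersurface $\{\varrho=0\}$ can be approximated by analytic ones with $\delta=-\infty$. Generic analytic perturbations of $Q\subset\CP^{n+1}$, for instance, satisfy the hypotheses of Theorems \ref{thm.continuation} and \ref{thm.projective}.

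\subsection{Non-sphericity cannot replace $(*)$}\label{sec.hopf}
The following quotient is of the kind considered in \cite{ccm}. The hypersurface
$$M=\{\im w=\re(z_1\bar z_2)+|z_1|^4\}\subset\C^3$$
has Levi signature $(1,1)$. Its equation is in Chern-Moser normal form with a nonzero quartic term, so it is not spherical. It is invariant under $(z_1,z_2,w)\mapsto(2z_1,8z_2,16w)$. The quotient $M'$ of $M\setminus\{0\}$ by this map is a compact hypersurface of a Hopf manifold. The projection sends every punctured neighborhood of $0$ onto $M'$, so it cannot be continued to $0$. Here $M$ is ruled by the lines $\{z_1=a,\ w=i\bar az_2+b\}$, where $\im b=|a|^4$.

\subsection{Levi-degenerate points of the source}
The hypersurface
$$M=\{(z,w)\in\C^2\times\C\ |\ \|z\|^4+|w|^2=1\}$$
is compact and of finite type. The open subset $M^+=M\cap\{z\neq0\}$ is strictly pseudoconvex. Let $\Gamma$ be a torsion-free cocompact group of automorphisms of the unit disc $\Delta$, acting discretely. Consider the maps
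$$(z,w)\mapsto(m(w)z,\gamma(w)),\qquad\gamma\in\Gamma,\quad m^4=\gamma' .$$
They form a group which acts freely and properly on $(\C^2\setminus\{0\})\times\Delta$, and cocompactly on $M^+$. The quotient $M'$ of $M^+$ is a compact, strictly pseudoconvex, real-analytic hypersurface.

It is not spherical. Indeed, a Cayley transform turns $M^+$ into $\{\im w=\|z\|^4,\ z\neq0\}$. Near $z=(1,0)$, we use the coordinates $\zeta_1=z_1^2-1$ and $\zeta_2=\sqrt2\,z_1z_2$, and absorb the pluriharmonic terms into $w$. The equation becomes
$$\im w=\|\zeta\|^2+\tfrac14|\zeta_2|^4+O(\|\zeta\|^5),$$
and the quartic term is not divisible by $\|\zeta\|^2$.

Every neighborhood in $M$ of a point of the circle $\{z=0\}$ contains a fundamental domain of $M^+$. So the projection $M^+\to M'$ cannot be continued to such a point, even as a holomorphic map. Thus Shafikov's theorem \cite{shafikov} for algebraic targets has no counterpart for non-spherical analytic targets in a general complex manifold. This example leaves open the case of targets in $\C^{n+1}$.

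\end{document}
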